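\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\chiorb}{\chi^{\mathrm{orb}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Aut}{Aut}

\newtheorem{theointro}{Theorem}
\renewcommand{\thetheointro}{\Alph{theointro}}
\newtheorem{corintro}[theointro]{Corollary}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[theo]{Definition}
\newtheorem{rmk}[theo]{Remark}

\title[SFK classes and parabolic polystability]{Scalar-flat K\"ahler classes on ruled surfaces and parabolic polystability}
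\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A K\"ahler class on an iterated blow-up of a ruled surface determines explicit parabolic weights. In genus at least one, we prove that a class of zero total scalar curvature contains a scalar-flat K\"ahler metric if and only if these weights are polystable. In genus zero the same holds on an explicit neighbourhood of the orbifold classes. For blow-ups at points in distinct fibres this proves a conjecture of LeBrun and Singer. We also prove the conjecture of Rollin and Singer that their existence theorem holds for sporadic parabolic structures.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a blow-up of a geometrically ruled surface $M\to\Sigma$ of genus $g$. We write SFK for ``scalar-flat K\"ahler'' and CSCK for ``constant scalar curvature K\"ahler''. A K\"ahler class $\Omega$ on $X$ can contain an SFK metric only if it is \emph{admissible}, that is, $c_1(X)\cdot\Omega=0$.

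For $X=M$, Burns and de Bartolomeis \cite{BB} showed that existence is equivalent to polystability of the underlying bundle. Using LeBrun's ansatz \cite{Le}, LeBrun and Singer \cite{LS} found a parabolic version of this criterion for blow-ups with a semi-free circle action. They conjectured that it holds without symmetry when $g\ge2$ \cite[Conjecture~2]{LS}.

Rollin and Singer \cite{RS05,RS09,RS} attached an iterated blow-up to each parabolic structure with rational weights. When the structure is polystable and not \emph{sporadic}, they obtained CSCK metrics on it by resolving an orbifold. In \cite{RS} they conjectured that the sporadic exception is unnecessary, and asked for a converse. Rollin \cite{Ro} proved a converse for surfaces without holomorphic vector fields, in classes close to the ray spanned by the fibre. These gluing results concern classes near the boundary of the K\"ahler cone. In this paper we treat all admissible classes when $g\geq 1$.

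\subsection{Statement of results}
Fix points $Q_1,\dots,Q_k$ in distinct fibres of $M$, with $k\ge1$. Given weights $w_j\in(0,1)$, the parabolic slope of a section $S\subset M$ is
\begin{equation}\label{eq:par}
S^2+\sum_{Q_j\notin S}w_j-\sum_{Q_j\in S}w_j .
\end{equation}
The structure is \emph{stable} if all slopes are positive. It is \emph{polystable} if it is stable, or if all slopes are non-negative and two disjoint sections have slope zero.

An \emph{iterated blow-up} $X$ is obtained by blowing up each $Q_j$, and then successively any number of nodes of the fibres. Each singular fibre $F_j$ is then a chain $\sum_{i=0}^rm_iC_i$, which we call a \emph{string}. Here $C_0$ is the proper transform of the original fibre and $C_r$ that of the first exceptional curve. Label $C_0$ by $(m_0,p_0)=(1,0)$, label $C_r$ by $(m_r,p_r)=(1,1)$, and label the blow-up of a node by the sum of the two adjacent labels. The blow-up used in \cite{RS} for the weight $p/q$ is the one whose unique $(-1)$-curve has label $(q,p)$.

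We always scale $\Omega$ so that a fibre has area $1$. For each string put $t_i=\sum_{l<i}m_l\,\Omega\cdot C_l$ and
\begin{equation}\label{eq:weights}
w_j(\Omega)=\sum_{i=0}^r(\Omega\cdot C_i)\,(p_i+1-t_i-t_{i+1}).
\end{equation}
We shall see that $0<w_j(\Omega)<1$. Let $q_j$ be the largest multiplicity in $F_j$, and set $\chiorb=2-2g-\sum_j(1-1/q_j)$.

\begin{theointro}\label{thm:A}
Let $\Omega$ be an admissible K\"ahler class on an iterated blow-up $X$. If $g=0$, assume that
\begin{equation}\label{eq:near}
4\sum_j\Big(\Omega\cdot F_j^{\red}-\frac1{q_j}\Big)<-\chiorb .
\end{equation}
Then $\Omega$ contains an SFK metric if and only if the parabolic structure with points $Q_j$ and weights $w_j(\Omega)$ is polystable.
\end{theointro}

\begin{rmk}
On the blow-ups of \cite{RS}, let $\Omega$ tend to an orbifold class, so that only the $(-1)$-curves retain area in the singular fibres. Then $w_j(\Omega)$ tends to the prescribed rational weight, and the left side of \eqref{eq:near} tends to $0$. Condition \eqref{eq:near} cannot simply be dropped (\S\ref{sec:g0}).
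\end{rmk}

\begin{corintro}\label{cor:B}
Let $g\ge1$ and let $X$ be the blow-up of $M$ at $Q_1,\dots,Q_k$, with exceptional curves $E_j$. An admissible K\"ahler class $\Omega$ contains an SFK metric if and only if the weights $\Omega\cdot E_j$ are polystable. If $g=1$, every admissible K\"ahler class contains an SFK metric.
\end{corintro}

For $g\ge2$ this is the conjecture of LeBrun and Singer for points in distinct fibres. We deduce both statements from Theorem~\ref{thm:main}, which also covers blow-ups at arbitrary distinct points. Our last result is the conjecture of \cite{RS}.

\begin{theointro}\label{thm:C}
The iterated blow-up attached in \cite{RS} to any parabolically polystable ruled surface with rational weights, sporadic or not, carries a CSCK metric. If $\chiorb<0$, it carries an SFK metric.
\end{theointro}

\subsection{A sporadic example}
On the second Hirzebruch surface, take six points of weight $1/3$ on a section of self-intersection $2$. This structure is sporadic and $\chiorb=-2$. No class near the orbifold class contains an SFK metric (\S\ref{sec:nonear}), so no refinement of the gluing at that orbifold can produce one. The metrics we find lie in classes where five of the fibres are close to orbifold fibres and the sixth is not.

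\subsection{Method and earlier work}
We verify K-stability directly. The passage from stability to metrics is due to Chen--Cheng \cite{CC}, Li \cite{Li}, Boucksom--Jonsson \cite{BJ22,BJ23}, Mesquita-Piccione \cite{MP} and Mesquita-Piccione--Witt Nystr\"om \cite{MW}. The ``only if'' part also uses Trusiani \cite{Tr}. Some of these works are recent preprints, and \S\ref{sec:facts} states what we take from them.

On a surface, their $\beta$-invariant is the integral of $(K+Z^{\red})\cdot(\Omega-Z)$ along a convex family of divisors $Z$. This is in the spirit of \cite{RT,DL}. The new step is to bound the integrand according to whether the horizontal part of $Z^{\red}$ has degree $0$, $1$ or at least $2$ over $\Sigma$. Only degree $1$ can destabilize, and it produces the parabolic slope.

\section{Slopes of sections}

\subsection{Definitions}\label{sec:def}
From now on $\pi:X\to\Sigma$ is a smooth ruled surface with at least one singular fibre. We write $K$ for its canonical class, $F$ for the class of a fibre, and $F_j$ for the singular fibres. The K\"ahler classes of $X$ are its ample real divisor classes.

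\begin{dfn}
A fibre is \emph{tame} if, for every section $S$, it supports a divisor $B$ with coefficients in $[0,1]$ such that $(K+S+B)\cdot C\le0$ for all its components $C$.
\end{dfn}

Smooth fibres are tame, with $B=0$. In a string only the two ends have multiplicity one, so $B=F_j^{\red}$ works. A smooth fibre blown up at distinct points is also tame: let $B$ be its proper transform, plus the exceptional curve met by $S$ if there is one.

Let $\Omega$ be a real class, positive on all fibre components, with $\Omega\cdot F=1$ and $K\cdot\Omega=0$. Fix a section $S$. For $0\le s<1$, let $N_s$ be the smallest effective vertical $\RR$-divisor such that
\[
\Omega_s=\Omega-sS-N_s
\]
is non-negative on all fibre components. This is the relative Zariski decomposition. The support of $N_s$ is negative definite and orthogonal to $\Omega_s$. The coefficients of $N_s$ are convex, non-decreasing and piecewise linear, and we extend them to $s=1$ by continuity. Put
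\[
\Phi_S(s)=\int_0^s(K+S)\cdot\Omega_t\,dt,\qquad \mu(S)=2\Phi_S(1).
\]
We call $\mu(S)$ the \emph{slope} of $S$. The function $\Phi_S$ plays the part of the extremal polynomial of \cite{ACGT}.

\begin{dfn}
The class $\Omega$ is \emph{stable} if $\mu(S)>0$ for all sections. It is \emph{strictly polystable} if $X$ has a non-trivial $\CC^*$-action along the fibres whose two fixed sections $S_0,S_\infty$ have slope zero. It is \emph{polystable} in either case.
\end{dfn}

For a set $J$ of fibres which are strings, write
\[
\kappa=2g-2+\sum_{j\in J}\Big(1-\frac1{q_j}\Big),\qquad
\eta=\sum_{j\in J}\Big(\Omega\cdot F_j^{\red}-\frac1{q_j}\Big)\ge0 .
\]
Our standing hypothesis will be:
\begin{itemize}
\item[(H)] All fibres are tame, and either $g\ge1$, or $g=0$ and $4\eta<\kappa$ for some $J$.
\end{itemize}

\begin{theo}\label{thm:main}
Under \textup{(H)}, an admissible K\"ahler class contains an SFK metric if and only if it is polystable.
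\end{theo}

\subsection{The contribution of a fibre}
Let $N'_j$ be the part of $dN_t/dt$ in $F_j$. It is effective, and $S+N_j'$ is orthogonal to the components of $N_t$ in $F_j$. Set
\[
\sigma_j(t)=S\cdot N'_j,\qquad \theta_j(t)=(K+S)\cdot N'_j .
\]
The class $\Omega_1$ vanishes on all fibre components, so $\Omega_1\equiv(\Omega_1\cdot S)F$. Hence
\begin{equation}\label{eq:Phi}
\Phi_S'(0)=\Omega\cdot S,\qquad \Phi_S'(1)=-\Omega_1\cdot S,\qquad \Phi_S''=2-2g-\sum_j\theta_j .
\end{equation}
Since $2\Phi_S(1)=\Phi_S'(0)+\Phi_S'(1)+\int_0^1(1-2t)\Phi_S''\,dt$, we obtain
\begin{equation}\label{eq:mu}
\mu(S)=S^2+\sum_jw_j(S),\qquad w_j(S)=\int_0^1\big(\sigma_j+(2t-1)\theta_j\big)\,dt .
\end{equation}
The number $w_j(S)$ depends on $S$ only through the component of $F_j$ that it meets. So the slopes form a closed discrete subset of $\RR$.

\begin{lemma}\label{lem:local}
If $F_j$ is tame, then $0\le\theta_j\le1$ and $w_j(S)>0$.
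\end{lemma}

\begin{proof}
Let $C_0$ be the component met by $S$, and $a=\Omega\cdot C_0\in(0,1)$. For $t<a$ we have $\sigma_j=\theta_j=0$. For $t>a$, the support $\Delta$ of $N_t$ in $F_j$ contains $C_0$.

We have $C\cdot N_j'=-C\cdot S$ for $C\subset\Delta$, and $C\cdot N'_j\ge0$ for the other components. Tameness therefore gives $\theta_j\le-B\cdot N'_j\le B\cdot S\le1$.

Now contract $(-1)$-curves in $\Delta$ until none is left, and mark images by a tilde. Then $S+N'_j$ is the pull-back of $\tilde S+\tilde N'_j$, so
\[
\theta_j=(\tilde K+\tilde S)\cdot\tilde N'_j\ge0,\qquad
\sigma_j=\tilde S^2-S^2+\tilde S\cdot\tilde N'_j .
\]
If $\tilde S$ meets no remaining curve of $\Delta$, then $C_0$ has been contracted and $\sigma_j\ge1$. Otherwise $\tilde S$ meets such a curve, with self-intersection $-e$ and coefficient $n$ in $\tilde N_j'$. Orthogonality gives $ne\ge1$, while $\sigma_j\ge n$ and $\theta_j\ge n(e-1)$. In both cases $\sigma_j+\theta_j\ge1$.

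For $t>a$ it follows that $\sigma_j+(2t-1)\theta_j\ge(1-\theta_j)+(2t-1)\theta_j\ge2t-1$. Thus $w_j(S)\ge a(1-a)$.
\end{proof}

A section moved by a $\CC^*$-action has $S^2\ge0$, and so has positive slope when the fibres are tame. In the strictly polystable case, therefore, all sections other than $S_0$ and $S_\infty$ have positive slope.

\subsection{Iterated blow-ups}\label{sec:chains}
Suppose that $F_j$ is any chain $\sum_{i=0}^r m_iC_i$ and that $S$ meets the end $C_0$. Define $t_i$ as in the introduction.

For $t\in(t_i,t_{i+1})$, the support of $N_t$ in $F_j$ is $C_0\cup\dots\cup C_{i-1}$. Indeed, as long as this is the support, $S+N'_j$ is orthogonal to every component except $C_i$. So $(S+N'_j)\cdot C_i=1/m_i$, and $\Omega_t\cdot C_i$ reaches zero at $t_{i+1}$. The claim follows by induction.

Since $K+S+F_j^{\red}$ is orthogonal to $C_0,\dots,C_{r-1}$, we get
\begin{equation}\label{eq:theta}
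\theta_j=-F_j^{\red}\cdot N'_j=1-\frac1{m_i}\quad\text{on }(t_i,t_{i+1}).
\end{equation}

Assume now that $F_j$ is a string. Then $\sum p_lC_l$ is the exceptional part of the pull-back of a local section through $Q_j$. Hence $S-\sum p_lC_l$ is orthogonal to $C_0,\dots,C_{r-1}$. This gives
\[
N'_j=\sum_{l<i}\Big(\frac{p_i}{m_i}m_l-p_l\Big)C_l,\qquad \sigma_j=\frac{p_i}{m_i},
\]
and therefore
\[
w_j(S)=\sum_i\int_{t_i}^{t_{i+1}}\frac{p_i+1-2t}{m_i}\,dt=w_j(\Omega).
\]
If $S$ meets $C_r$, we reverse the chain and replace $p_i$ by $m_i-p_i$. The result is $w_j(S)=1-w_j(\Omega)$. Both values are positive by Lemma~\ref{lem:local}.

A section of $M$ loses one unit of self-intersection at each $Q_j$ that it contains. So on an iterated blow-up, \emph{$\mu(S)$ is the parabolic slope \eqref{eq:par} for the weights $w_j(\Omega)$.}

The slopes of two disjoint sections of $M$ add up to twice the total weight of the points lying on neither. If both slopes vanish, the $\CC^*$-action fixing these sections thus lifts to $X$. Conversely, a $\CC^*$-action on $X$ along the fibres descends to $M$. The two notions of polystability therefore agree.

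\subsection{Lower bounds for $\Phi_S$}
Assume that all fibres are tame. By \eqref{eq:Phi}, \eqref{eq:theta} and Lemma~\ref{lem:local}, for any $J$ we have
\begin{equation}\label{eq:conc}
-\Phi_S''(t)\ge\kappa-\eta_S(t),\qquad\text{where }\eta_S\ge0,\quad\int_0^1\eta_S=\eta .
\end{equation}
The Green function $\min(s,t)(1-\max(s,t))$ of $[0,1]$ is at most $s(1-s)$, and its integral in $t$ is $s(1-s)/2$. Hence
\begin{equation}\label{eq:green}
\Phi_S(s)\ge\frac s2\,\mu(S)+s(1-s)\Big(\frac\kappa2-\eta\Big).
\end{equation}

\begin{lemma}\label{lem:Phi}
Let $\Omega$ be an admissible K\"ahler class satisfying \textup{(H)}.
\begin{enumerate}
\item If $\Omega$ is polystable, there is $\delta>0$ such that $\Phi_S(s)\ge\delta s$ on $[0,1]$ whenever $\mu(S)>0$, and on $[0,2/3]$ whenever $\mu(S)=0$.
\item If $\mu(S)\le0$, or if $S$ is fixed by a non-trivial $\CC^*$-action along the fibres, then $\Omega_s$ is nef for all $s\in[0,1]$.
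\end{enumerate}
\end{lemma}

\begin{proof}
(1) The positive slopes are bounded away from zero, and at most two sections have slope zero. For $g=0$ apply \eqref{eq:green}. For $g\ge1$ use that $\Phi_S$ is concave with $\Phi_S(0)=0$ and $\Phi'_S(0)>0$.

(2) We first show that $\Omega_1\cdot S>0$. Let $\mu(S)\le0$. If $g\ge1$, concavity gives $\Phi_S'(1)<0$. If $g=0$, then
\[
\Phi'_S(1)=\Phi_S(1)+\int_0^1t\,\Phi_S''\,dt\le\eta-\kappa/2<0 .
\]
If instead $S=S_0$ is a fixed section, the singular fibres are chains joining $S_0$ to $S_\infty$. By \S\ref{sec:chains}, $N_1$ does not meet $S_\infty$, so $\Omega_1\cdot S_0=\Omega_1\cdot S_\infty=\Omega\cdot S_\infty>0$.

The function $\Omega_s\cdot S$ is concave, so it is positive on $[0,1]$. Moreover
\[
\Omega_s\equiv(1-s)S+(N_1-N_s)+(\Omega_1\cdot S)F .
\]
This is an effective divisor, and $\Omega_s$ is non-negative on each of its components. Hence $\Omega_s$ is nef.
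\end{proof}

\section{Divisorial measures on surfaces}

\subsection{Facts about K-stability}\label{sec:facts}
Let $\Omega$ be a K\"ahler class. A \emph{divisorial valuation} is either the trivial valuation $v_0$, or $c\ord_C$ with $c>0$ rational and $C$ a prime divisor over $X$. Its log discrepancy is $A(v_0)=0$ or $A(c\ord_C)=cA(C)$. A \emph{divisorial measure} is a probability measure supported on finitely many such valuations.

We write $E$ for the Monge--Amp\`ere energy, normalized by $E(\psi+c)=E(\psi)+c$. The same letter is used for $\Omega$-psh functions on the Berkovich space of $X$ and for ordinary potentials. For a probability measure $\nu$ on the Berkovich space, set
\[
\|\nu\|_\Omega=\sup_\psi\Big(E(\psi)-\int\psi\,d\nu\Big),\qquad \Ent(\nu)=\int A\,d\nu .
\]

Given $v_0$, valuations $v_i=c_i\ord_{C_i}$ for $1\le i\le l$, and $b=(b_0,\dots,b_l)\in\RR^{l+1}$, choose a smooth model $\rho:Y\to X$ containing the $C_i$. Let $D_\tau$ be the smallest effective $\RR$-divisor on $Y$ whose coefficient along $C_i$ is at least $(\tau-b_i)/c_i$ for all $i\geq 1$. For any $\tau_-\le\min b_i$ put
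\[
f_\Omega(b)=\tau_-+\frac1{\Omega^2}\int_{\tau_-}^{b_0}\vol(\rho^*\Omega-D_\tau)\,d\tau .
\]
We use the following results.

\begin{enumerate}
\item[(F1)] \cite{BJ22,BJ23,MW}. If $\|\nu\|_\Omega<\infty$, the supremum is attained at a unique $\varphi_\nu$ with $\sup\varphi_\nu=\varphi_\nu(v_0)=0$, and $\nu$ is its Monge--Amp\`ere measure. The energy $\|\nu\|_\Omega$ is differentiable in $\Omega$. The non-Archimedean Mabuchi energy of $\varphi_\nu$ is
\[
\beta(\nu)=\Ent(\nu)+\frac d{d\varepsilon}\Big|_{\varepsilon=0}\|\nu\|_{\Omega+\varepsilon K}.
\]
\item[(F2)] \cite{BJ23,MW}. We have $f_\Omega(b)=\max\{E(\psi):\psi(v_i)\le b_i\text{ for all }i\}$. Equivalently, $f_\Omega$ is concave and $\|\sum\xi_i\delta_{v_i}\|_\Omega=\sup_b(f_\Omega(b)-\sum\xi_ib_i)$. On our surfaces the real case also follows from the rational case by continuity in $\Omega$.
\item[(F3)] \cite{BJ23}, \cite[\S7]{MW}. If $\nu$ has finite energy and entropy, there are divisorial measures $\nu_n$ with $\Ent(\nu_n)\to\Ent(\nu)$, $\beta(\nu_n)\to\beta(\nu)$, and $\varphi_{\nu_n}\to\varphi_\nu$ at every divisorial valuation.
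\item[(F4)] \cite{Li,MP}. Let $(u_t)$ be a finite energy geodesic ray from $0$, with $\sup u_t=0$ and $E(u_t)=-t$, along which the Mabuchi energy $\cM$ is bounded above. Then its non-Archimedean limit, defined by Lelong numbers, is $\varphi_\nu$ for some $\nu$ with $E(\varphi_\nu)=-1$ and $\beta(\nu)\le0$.
\item[(F5)] If $\cM$ is coercive, then $\Omega$ contains a CSCK metric \cite{CC}. Let $T$ be a maximal compact torus of the linear automorphism group. The same conclusion holds if the Futaki invariant vanishes on $T$ and $\cM$ is coercive modulo $T_\CC$ on $T$-invariant potentials \cite{He}; see also the introduction of \cite{BJT}.
\item[(F6)] If $\Aut_0(X)$ is trivial and $\Omega$ contains a CSCK metric, then $\beta(\nu)>0$ for every divisorial $\nu\ne\delta_{v_0}$. Indeed $\Omega$ is uniformly K-stable \cite{DR,SD}, hence uniformly K-stable for models \cite{Tr}, and the valuative criterion of \cite{MW} applies.
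\end{enumerate}

\subsection{A formula for $\beta$}
Let $\Omega$ be admissible. We omit $\rho^*$ from the notation. Put
\[
\tau_+=\sup\{\tau\le b_0:\Omega-D_\tau\text{ is big}\}.
\]
For $\tau<\tau_+$, let $P_\tau$ be the positive part of the Zariski decomposition of $\Omega-D_\tau$. Write $\Omega=P_\tau+Z_\tau$, where $Z_\tau$ is $D_\tau$ plus the negative part.

Thus $Z_\tau$ is the smallest divisor $Z\ge D_\tau$ such that $\Omega-Z$ is nef. Its coefficients are therefore convex and non-decreasing in $\tau$, and they vanish for $\tau\ll0$. We call $(Z_\tau)_{\tau<\tau_+}$ a \emph{test curve}, and set
\[
e(\tau)=\sum_{C\subset Z_\tau}A(C)\,C\cdot P_\tau\ge0,\qquad h(\tau)=K\cdot P_\tau+e(\tau).
\]
If a curve $C\subset Y$ is not contained in $Z_\tau$, then
\begin{equation}\label{eq:notin}
0\le C\cdot P_\tau\le C\cdot\Omega .
\end{equation}
In particular $C\cdot P_\tau=0$ if $C$ is also $\rho$-exceptional. Since $K_Y=K+\sum(A(C)-1)C$, it follows that
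\[
h(\tau)=(K_Y+Z_\tau^{\red})\cdot P_\tau .
\]

\begin{prop}\label{prop:beta}
Let $\nu=\sum_{i=0}^l\xi_i\delta_{v_i}$ be a divisorial measure, where $\xi_i=0$ is allowed. If $b$ maximizes $f_\Omega(b)-\sum\xi_ib_i$, then
\[
\Ent(\nu)=\frac2{\Omega^2}\int_{-\infty}^{\tau_+}e\,d\tau,\qquad
\beta(\nu)=\frac2{\Omega^2}\int_{-\infty}^{\tau_+}h\,d\tau .
\]
One may take $b_i=\varphi_\nu(v_i)$. In that case $\tau_+\le0$, and for any curve $S\subset X$ with coefficient $s(\tau)$ in $Z_\tau$ and any rational $c>0$,
\begin{equation}\label{eq:value}
\varphi_\nu(c\ord_S)\le\sup_{\tau<\tau_+}\big(\tau-c\,s(\tau)\big).
\end{equation}
\end{prop}

\begin{proof}
The volume is locally Lipschitz. At a big class with positive part $P$, its derivative in the direction $\gamma$ is $2P\cdot\gamma$ \cite{BFJ}. By convexity of $D_\tau$, the class $\Omega-D_\tau$ is not pseudo-effective for $\tau_+<\tau<b_0$. We may therefore differentiate $f$ under the integral sign.

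Replacing each $b_i$ by $b_i+\varepsilon A(v_i)$ lowers the coefficient of each component $C$ of $D_\tau$ by $\varepsilon A(C)$, for small $\varepsilon$. The other components of $Z_\tau$ are orthogonal to $P_\tau$. So the derivative of $f_\Omega$ in this direction is $\frac2{\Omega^2}\int e$. As $b$ is a maximum point, this derivative equals $\sum\xi_iA(v_i)=\Ent(\nu)$.

Next, $\|\nu\|_{\Omega+\varepsilon K}\ge f_{\Omega+\varepsilon K}(b)-\sum\xi_ib_i$, with equality at $\varepsilon=0$. The two sides thus have the same derivative there. Because $K\cdot\Omega=0$, this derivative is $\frac2{\Omega^2}\int K\cdot P_\tau$. This proves the formula for $\beta$.

For $b_i=\varphi_\nu(v_i)$, (F2) gives $f_\Omega(b)\ge E(\varphi_\nu)=\|\nu\|_\Omega+\sum\xi_ib_i$. So $b$ is a maximum point, $f_\Omega(b)=E(\varphi_\nu)$, and $\tau_+\le b_0=0$.

Let $b'$ be the right side of \eqref{eq:value}. Adjoin the valuation $c\ord_S$ with parameter $b'$. For $\tau<\tau_+$ the new divisor lies between $D_\tau$ and $Z_\tau$, so $f_\Omega$ is unchanged. By (F2) there is $\psi$ with $E(\psi)=E(\varphi_\nu)$, $\psi(v_i)\le\varphi_\nu(v_i)$ and $\psi(c\ord_S)\le b'$. The uniqueness in (F1) forces $\psi=\varphi_\nu$.
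\end{proof}

Suppose that $S$ is a section with $\Omega_s$ nef for all $s\in[0,1]$. For $\nu=\delta_{\ord_S}$ we may take $b=(1,0)$. Then $\tau_+=1$, and $P_\tau=\Omega_\tau$, $h=\Phi_S'$ on $(0,1)$. Hence
\begin{equation}\label{eq:betaS}
\beta(\delta_{\ord_S})=\mu(S)/\Omega^2 .
\end{equation}

\section{The main estimate}

In this section $\Omega$ is an admissible K\"ahler class satisfying (H). The positive constants $\delta$, $\lambda$, $c_0$, $c_1$ depend only on $X$ and $\Omega$, and $\delta$ may decrease from line to line.

\subsection{Pointwise bounds}
Fix a test curve and $\tau<\tau_+$, and drop $\tau$ from the notation. Put $\bar Z=\rho_*Z$ and $\bar P=\Omega-\bar Z$, which is nef on $X$. Let $\Gamma$ be the horizontal part of $Z^{\red}$, and $d=P\cdot F>0$. Since $P$ is nef and $\Omega\cdot P\le\Omega^2$, we have $|K\cdot P|\le c_0$.

\begin{lemma}\label{lem:lc}
If $\Theta$ is an effective $\RR$-divisor supported on $\bar Z$ and $(X,\Theta)$ is log canonical, then $h\ge(K+\Theta)\cdot\bar P$.
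\end{lemma}

\begin{proof}
The coefficient of a curve $C$ in $\rho^*\Theta$ is at most $A(C)$. A component of $\rho^*\Theta$ which is not in $Z$ is exceptional, and so is orthogonal to $P$ by \eqref{eq:notin}. Hence $\Theta\cdot\bar P\le e$.
\end{proof}

\begin{lemma}\label{lem:small}
There are $\delta,\lambda\in(0,1)$ such that $h\ge\delta$ whenever $0<\Omega\cdot\bar Z\le\lambda\Omega^2$.
\end{lemma}

\begin{proof}
Put $u=\Omega\cdot\bar Z$. By Seshadri's criterion, $\bar Z$ has multiplicity at most $c_1u$ at every point. So $\Theta=\bar Z/(c_1u)$ is log canonical, and
\[
h\ge(K+\Theta)\cdot(\Omega-\bar Z)=\frac1{c_1}-K\cdot\bar Z-\frac{\bar Z^2}{c_1u}.
\]
Here $K\cdot\bar Z=O(u)$, and $\bar Z^2\le u^2/\Omega^2$ by the Hodge index theorem.
\end{proof}

The next lemma is a simple case of the known positivity of relative log canonical classes; compare \cite{CP}.

\begin{lemma}\label{lem:psef}
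Let $F_y$ be the fibre of $Y$ over $y\in\Sigma$. If $\Gamma\cdot F\ge2$, then
\[
K_Y+\Gamma-(2g-2)F-\sum_y(F_y-F_y^{\red})
\]
is pseudo-effective.
\end{lemma}

\begin{proof}
Choose a finite cover $\Sigma'\to\Sigma$ over which $\Gamma$ contains two distinct sections, and let $Y'$ be the normalization of $Y\times_\Sigma\Sigma'$. Let $w$ be a rational function on $Y'$ whose horizontal divisor is the difference of these sections. Let $\alpha\ne0$ be a meromorphic $1$-form on $\Sigma$. Take a finite set $R\subset\Sigma$ containing the branch points, the zeros and poles of $\alpha$, and the images of the singular fibres.

For a local coordinate $z$ on $\Sigma$, the form $d\log w\wedge d\log z$ has at most simple poles. Its horizontal poles lie over $\Gamma$. Log canonical divisors pull back to log canonical divisors under $Y'\to Y$. Hence $d\log w\wedge\alpha$ is a non-zero section of the pull-back of
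\[
K_Y+\Gamma+\sum_{y\in R}F_y^{\red}-\pi^*\Big(K_\Sigma+\sum_{y\in R}y\Big).
\]
Pushing its divisor forward to $Y$ proves the lemma.
\end{proof}

\begin{prop}\label{prop:three}
The following bounds hold.
\begin{enumerate}
\item[(a)] If $\Gamma=0$, then $h\ge0$.
\item[(b)] If $\Gamma$ is a section $S$, with coefficient $s$ in $Z$, then $h\ge\Phi_S'(s)$.
\item[(c)] If $\Gamma\cdot F\ge2$, then $h\ge\kappa d-\eta$ for any $J$. In particular $h\ge0$ if $g\ge1$.
\end{enumerate}
\end{prop}

\begin{proof}
In case (a) let $S$ be any section. In cases (a) and (b), let $V$ be the vertical part of $\bar Z$. Let $B$ be the sum of the divisors given by tameness for $S$, and let $\Delta$ be the part of $B$ supported on $V$. A component $C$ of $V$ does not occur in $B-\Delta$, so
\begin{equation}\label{eq:anti}
(K+S+\Delta)\cdot C\le(K+S+B)\cdot C\le0 .
\end{equation}
The support of $S+\Delta$ has simple normal crossings, so $(X,S+\Delta)$ is log canonical.

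(a) Lemma~\ref{lem:lc} and \eqref{eq:anti} give $h\ge(K+\Delta)\cdot(\Omega-V)\ge\Delta\cdot\Omega\ge0$.

(b) The class $\bar P=\Omega-sS-V$ is nef, so $V\ge N_s$. Thus $\bar P=\Omega_s-V'$ with $V'$ effective and supported on $V$. Lemma~\ref{lem:lc} and \eqref{eq:anti} give
\[
h\ge(K+S+\Delta)\cdot(\Omega_s-V')\ge(K+S+\Delta)\cdot\Omega_s\ge(K+S)\cdot\Omega_s .
\]

(c) Intersect the class of Lemma~\ref{lem:psef} with $P$. Add the vertical components of $Z^{\red}$, and discard the non-negative contributions of the fibres outside $J$. We get
\[
h\ge(2g-2)d+\sum_{j\in J}\Big(d-\sum_{C\subset F_j,\ C\not\subset Z}C\cdot P\Big).
\]
By \eqref{eq:notin}, only curves of $X$ contribute to the inner sum. Their multiplicities satisfy $m_C\le q_j$, and $\sum m_C\,C\cdot P\le d$. Using \eqref{eq:notin} again, the inner sum is at most
\[
\frac d{q_j}+\sum_{C\subset F_j\subset X}\Big(1-\frac{m_C}{q_j}\Big)C\cdot\Omega
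=\frac d{q_j}+\Omega\cdot F_j^{\red}-\frac1{q_j}.
\]
This proves the bound. For $g\ge1$ take $J=\emptyset$.
\end{proof}

\subsection{Integration along a test curve}

\begin{theo}\label{thm:est}
Suppose that $\Omega$ is polystable. There is $\delta>0$ with the following property. Take any test curve and any $\tau_*\le\tau_+$ such that every section of slope zero has coefficient at most $2/3$ in $Z_\tau$ for $\tau<\tau_*$. Then
\[
\int_{-\infty}^{\tau_+}h\,d\tau\ \ge\ \delta\int_{-\infty}^{\tau_+}e\,d\tau-c_0(\tau_+-\tau_*).
\]
\end{theo}

\begin{proof}
Let $\tau_0\le\tau_1\le\tau_2$ be the suprema of the $\tau<\tau_*$ for which, respectively, $\bar Z_\tau=0$, $\Gamma_\tau=0$ and $\Gamma_\tau\cdot F\le1$. Cases (a), (b), (c) of Proposition~\ref{prop:three} apply on $(-\infty,\tau_1)$, $(\tau_1,\tau_2)$, $(\tau_2,\tau_*)$. The section $S$ in case (b) does not depend on $\tau$, because $Z_\tau$ increases.

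\emph{Step 1.} On $(\tau_1,\tau_*)$, the function $x(\tau)=Z_\tau\cdot F=1-d(\tau)$ is convex, less than $1$, and strictly increasing from $0$. Let $\tau_1<\tau'\le\tau_*$, and let $\Psi$ be a Lipschitz function with $\Psi(0)=0$ and $\Psi(x)\ge\delta x$ on $[0,x(\tau')]$. We claim that
\begin{equation}\label{eq:layer}
\int_{\tau_1}^{\tau'}\Psi'(x(\tau))\,d\tau\ge\delta(\tau'-\tau_1).
\end{equation}
Indeed $d\tau/dx$ is non-increasing, so it equals $\int\mathbf 1_{[0,r]}\,d\gamma(r)$ for a positive measure $\gamma$ on $(0,x(\tau')]$. The left side of \eqref{eq:layer} is then $\int\Psi\,d\gamma$, and the right side is $\delta\int r\,d\gamma(r)$.

\emph{Step 2.} We find an interval $I\subset(\tau_0,\tau_*)$, possibly empty, such that $\int_Ih\ge\delta|I|$ and $h\ge0$ on the rest of $(-\infty,\tau_*)$.

If $g\ge1$, take $I=(\tau_1,\tau_2)$ and apply \eqref{eq:layer} to $\Psi=\Phi_S$. Its hypothesis holds by Lemma~\ref{lem:Phi}(1) and the choice of $\tau_*$.

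If $g=0$, take $I=(\tau_1,\tau_*)$ and put $x_2=x(\tau_2)$. Define $\Psi=\Phi_S$ on $[0,x_2]$, and extend it to $[0,1]$ by $\Psi'(x)=\kappa(1-x)-\eta$. Then $h\ge\Psi'(x(\tau))$ on $I$. As before, $\Psi(x)\ge\delta x$ on $[0,x_2]$. By \eqref{eq:green},
\begin{align*}
\Psi(1)&\ge\frac{x_2}2\mu(S)+x_2(1-x_2)\Big(\frac\kappa2-\eta\Big)+\frac\kappa2(1-x_2)^2-\eta(1-x_2)\\
&\ge\frac{x_2}2\mu(S)+(1-x_2)\Big(\frac\kappa2-2\eta\Big).
\end{align*}
(If $\tau_1=\tau_2$, then $x_2=0$ and no section is involved.) Either $\mu(S)\ge\delta$ or $x_2\le2/3$, so $\Psi(1)\ge\delta$. Since $\Psi$ is concave on $[x_2,1]$, we have $\Psi(x)\ge\delta x$ there too. Now \eqref{eq:layer} applies.

\emph{Step 3.} On $(\tau_0,\tau_*)$, the function $\Omega\cdot\bar Z_\tau$ is convex and positive, starts from $0$, and is at most $\Omega^2$. By Lemma~\ref{lem:small}, $h\ge\delta$ on the initial subinterval of length $\lambda(\tau_*-\tau_0)$. Together with Step~2 this gives
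\[
H:=\int_{-\infty}^{\tau_*}h\,d\tau\ge\delta\lambda(\tau_*-\tau_0).
\]
We have $h=e$ for $\tau<\tau_0$, and $|h-e|\le c_0$ always. Hence
\[
\int_{-\infty}^{\tau_*}e\,d\tau\le H+c_0(\tau_*-\tau_0)\le\Big(1+\frac{c_0}{\delta\lambda}\Big)H .
\]
Finally $h\ge e-c_0$ on $(\tau_*,\tau_+)$, and the theorem follows.
\end{proof}

\section{Proof of the main results}

\subsection{The correspondence}
Assume (H). The group $\Aut_0(X)$ acts on $\Sigma$ and fixes the images of the singular fibres. There is at least one such point, and there are at least three if $g=0$, since then $\kappa>0$. So the action on $\Sigma$ is trivial. Thus $\Aut_0(X)$ is a linear algebraic group acting faithfully on the generic fibre, and its tori have dimension at most one.

Suppose that $\CC^*$ acts effectively. Then $\delta_{\ord_{S_0}}$ and $\delta_{\ord_{S_\infty}}$ are the Monge--Amp\`ere measures of the two product test configurations. By Lemma~\ref{lem:Phi}(2) and \eqref{eq:betaS}, each of $\mu(S_0)$ and $\mu(S_\infty)$ is a non-zero multiple of the Futaki invariant of the action.

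\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Necessity.} Let $\Omega$ contain an SFK metric. If $\Aut_0(X)$ is non-trivial, it is reductive by the Matsushima--Lichnerowicz theorem, and so contains $\CC^*$. The Futaki invariant vanishes, so $\Omega$ is strictly polystable.

If $\Aut_0(X)$ is trivial, a section with $\mu(S)\le0$ would give $\beta(\delta_{\ord_S})\le0$, by Lemma~\ref{lem:Phi}(2) and \eqref{eq:betaS}. This contradicts (F6), so $\Omega$ is stable.

\emph{Sufficiency: normalized potentials.} Let $\Omega$ be polystable and fix a K\"ahler form $\omega\in\Omega$, with $\cM(0)=0$. In the stable case, let $\cN$ be the set of K\"ahler potentials with $\sup u=0$.

In the strictly polystable case we take $\omega$ to be $S^1$-invariant and add a normalization, modelled on the one used for toric surfaces in \cite{Do}. Choose a small closed disc $U\subset\Sigma$ avoiding the singular fibres. Near it, identify $X$ equivariantly with a product, with fibre coordinate $w$ such that $S_0=\{w=0\}$. We normalize $dd^c$ so that $dd^c\log|w|=[S_0]$. On $U\times\CC$ we can write $\omega=dd^c\phi$, with $\phi$ invariant and $\phi=\max(\log|w|,0)+O(1)$.

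For an invariant potential $u$, let $G_u(x)$ be the mean of $\phi+u$ over $U\times\{|w|=e^x\}$. This function is convex, and its derivative increases from $0$ to $1$. The action of $\RR_{>0}\subset\CC^*$ translates $x$, up to adding constants to $G_u$. Let $\cN$ be the set of invariant potentials with $\sup u=0$ and $G_u'(0)=1/2$. Every invariant metric in $\Omega$ is $\CC^*$-equivalent to one defined by an element of $\cN$.

The $\omega$-psh functions with supremum $0$ are bounded in $L^1$, and $G_u$ is $1$-Lipschitz. So $G_u(0)$ is bounded below on $\cN$. Since $G_u(x)\ge G_u(0)+x/2$, there is a constant $c_2$ such that
\begin{equation}\label{eq:norm}
\text{the mean of $u$ over $U\times\{|w|=e^x\}$ is at least $-|x|/2-c_2$}
\end{equation}
for all $x\in\RR$ and $u\in\cN$.

The Futaki invariant vanishes, so $\cM$ is $\CC^*$-invariant. By (F5), it suffices in both cases to prove that $\cM\ge-\delta E-\mathrm{const}$ on $\cN$, for some $\delta>0$.

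\emph{Sufficiency: a destabilizing ray.} If this fails, there are $u^n\in\cN$ with $E(u^n)\to-\infty$ and $\cM(u^n)\le-E(u^n)/n$. We apply the standard argument based on the convexity of $\cM$ and the compactness of sets of bounded entropy \cite{DH,BBJ}. A subsequence of the geodesic segments from $0$ to $u^n$ converges to a ray $(u_t)$ with $\sup u_t=0$, $E(u_t)=-t$ and $\cM(u_t)\le0$. Let $\nu$ be given by (F4).

In the strictly polystable case, each segment lies above the constant subgeodesic $u^n$. Hence every $u_t$ satisfies \eqref{eq:norm}. Let $c>0$ be rational and $a=-\varphi_\nu(c\ord_{S_0})$. By the definition of the non-Archimedean limit, near $S_0$ and over $U$ we have
\[
u_t\le a\log\max(e^{-t},|w|^{1/c})+O(1).
\]
Taking $|w|=e^{-ct}$ and letting $t\to\infty$, we see from \eqref{eq:norm} that $a\le c/2$. The same argument applies to $S_\infty$. Thus
\begin{equation}\label{eq:half}
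\varphi_\nu(c\ord_S)\ge-c/2\qquad\text{for }S=S_0,S_\infty .
\end{equation}

\emph{Sufficiency: conclusion.} Take $\nu_n$ as in (F3), with the test curves defined by $b_i=\varphi_{\nu_n}(v_i)$. In the stable case, Theorem~\ref{thm:est} with $\tau_*=\tau_+$ and Proposition~\ref{prop:beta} give $\beta(\nu_n)\ge\delta\Ent(\nu_n)$.

In the strictly polystable case fix $c$, and let $S$ be $S_0$ or $S_\infty$. For large $n$, \eqref{eq:half} and \eqref{eq:value} provide $\tau<\tau_+\le0$ with $\tau-c\,s(\tau)>-2c/3$. Then $\tau>-c$ and $s(\tau)<2/3$. So Theorem~\ref{thm:est} applies with $\tau_*=-c$, and
\[
\beta(\nu_n)\ge\delta\Ent(\nu_n)-2c_0c/\Omega^2 .
\]

Let $n\to\infty$ and then $c\to0$. In both cases $0\ge\beta(\nu)\ge\delta\Ent(\nu)$. As $A>0$ away from $v_0$, this forces $\nu=\delta_{v_0}$ and $\varphi_\nu=0$, which contradicts $E(\varphi_\nu)=-1$. Hence $\Omega$ contains a CSCK metric. It is scalar-flat because $K\cdot\Omega=0$.
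\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A} and Corollary~\ref{cor:B}]
Strings are tame, and \eqref{eq:near} is the inequality $4\eta<\kappa$ when $J$ is the set of all singular fibres. So Theorem~\ref{thm:A} follows from Theorem~\ref{thm:main} and \S\ref{sec:chains}.

For a simple blow-up, \eqref{eq:weights} reduces to $\Omega\cdot E_j$. If moreover $g=1$, then $\Phi_S''=0$ by \eqref{eq:Phi} and \eqref{eq:theta}. Thus $\mu(S)=2\,\Omega\cdot S>0$ for every section.
\end{proof}

\subsection{Sporadic structures}
A strictly polystable structure, with disjoint sections $S_1,S_2$ of slope zero, is \emph{sporadic} if the following holds up to exchanging them. The points on $S_1$ have weights $1/q_j$, the points on $S_2$ have weights $1-1/q_j$, and the base is not a sphere with exactly two marked points.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The non-sporadic case is the main theorem of \cite{RS}. If there are no marked points, $M$ has locally product CSCK metrics, including scalar-flat ones when $g\geq2$. So consider a sporadic structure with $k\ge1$ and weights $\alpha_j$. The $\CC^*$-action fixing $S_1$ and $S_2$ lifts to $X$.

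Since $S_1$ has slope zero, $n=\sum1/q_j$ is an integer, and $1\le n\le k/2$. Hence $\chiorb=2-2g-k+n$ is an integer too.

\smallskip
\noindent\textbf{Case $\chiorb<0$.} Let $J=\{1,\dots,k-1\}$. Then $\kappa=-\chiorb-(1-1/q_k)>0$. For $j\in J$, choose positive areas on the components of $F_j$, concentrated on the $(-1)$-curve. We can do this so that $4\eta<\kappa$ and each $w_j(\Omega)$ is as close to $\alpha_j$ as we wish.

The weight $w_k(\Omega)$ tends to $0$ when the area of $F_k$ concentrates on $C_0$, and to $1$ when it concentrates on $C_r$. So it takes every value in $(0,1)$, and we can choose the areas in $F_k$ so that $\mu(S_1)=0$. Then $\mu(S_2)=0$ as well.

These areas and the condition $K\cdot\Omega=0$ determine a class $\Omega$. For $S=S_1,S_2$, equations \eqref{eq:Phi} and \eqref{eq:conc} give
\[
\Omega\cdot S=-\int_0^1(1-t)\Phi_S''\,dt\ge\frac\kappa2-\eta>0 .
\]
Thus $\Omega$ is positive on all $\CC^*$-invariant curves. These have finitely many classes and generate the cone of curves, so $\Omega$ is K\"ahler. It is strictly polystable and satisfies (H). By Theorem~\ref{thm:main} it contains an SFK metric.

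\smallskip
If $\chiorb\ge0$, then $g=0$ and $k-n\le2$. As $k=2$ is excluded, either $k=4$ and all $q_j=2$, or $k=3$ and $n=1$. For these cases we use the equivariant form of the gluing theorem of Arezzo and Pacard \cite{AP06,AP09}, as in \cite[\S4.1]{RS}. If a finite group of holomorphic isometries preserves the set of gluing points, only invariant Killing potentials give obstructions. In particular, the construction succeeds in two situations:
\begin{itemize}
\item there is no non-zero invariant potential of mean zero;
\item these potentials form a line, the gluing points are smooth, and a generator takes both signs on them.
\end{itemize}

\smallskip
\noindent\textbf{Case $k=4$.} Here $X$ is the minimal resolution of the CSCK orbifold $(\mathbb T\times\CP^1)/\ZZ_2$, where $\mathbb T$ is an elliptic curve and the involution is $(z,w)\mapsto(-z,-w)$. The holomorphic vector fields of the orbifold are the multiples of $w\partial_w$. This field changes sign under the isometry $w\mapsto1/w$, so the gluing theorem applies.

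\smallskip
\noindent\textbf{Case $k=3$.} Let $X^s$ be the simple blow-up of $M$ at the $Q_j$. On it, $S_1^2=-2$ and $S_2^2=-1$. Contract $S_2$ and the three fibre components meeting $S_1$. This presents $X^s$ as the blow-up of $\CP^2$ at three points $z_1,z_2,z_3$ of a line and a point $z_0$ off that line.

Such a configuration is projectively unique. We may therefore assume that it is preserved by the symmetric group on three letters, acting on $\CC\oplus\CC^2$ by the trivial and standard representations. The invariant Killing potentials of mean zero are the multiples of the Hamiltonian $\phi$ of our circle action. It equals $2/3$ at $z_0$ and $-1/3$ on the line. So $X^s$ has CSCK metrics in classes whose exceptional areas $a_i$ are arbitrarily small.

Up to a non-zero factor, the Futaki invariant is a smooth function of these areas of the form $\sum a_i\phi(z_i)+O(|a|^2)$; see \cite{Sz}. Its derivative in $a_0$ is thus non-zero at our class. The set of classes containing extremal metrics is open \cite{LSim}. Hence $X^s$ has the following property:
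\begin{itemize}
\item[($*$)] there is a compact segment of K\"ahler classes, each containing an extremal metric, at whose ends the Futaki invariant has opposite signs.
\end{itemize}

The surface $X$ is obtained from $X^s$ by successive blow-ups $p:X''\to X'$ at fixed points of the circle. The circle is a maximal torus at each stage, since there are three singular fibres. We check that ($*$) passes from $X'$ to $X''$.

By \cite[Corollary~B]{BJT}, the following holds. Suppose that $[\omega]$ contains an extremal metric, and that invariant K\"ahler forms $\omega_i$ on $X''$ converge smoothly to $p^*\omega$ with $\omega_i\ge(1-o(1))p^*\omega$. Then $[\omega_i]$ contains an extremal metric for large $i$.

Represent the segment on $X'$ by a segment of invariant K\"ahler forms $\omega_t$, and fix an invariant K\"ahler form $\omega''$ on $X''$. By this result and compactness in $t$, all the classes $[p^*\omega_t+\varepsilon\omega'']$ contain extremal metrics once $\varepsilon>0$ is small. By the localization formula, their Futaki invariants converge to those of $[\omega_t]$ as $\varepsilon\to0$. So $X''$ satisfies ($*$).

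Hence $X$ satisfies ($*$). At a zero of the Futaki invariant on the segment, the extremal metric is CSCK.
\end{proof}

\section{Further remarks}

\subsection{Sporadic structures near the orbifold class}\label{sec:nonear}
Consider a sporadic structure with all $q_j\ge3$. Read from $S_2$, each string has labels
\[
(1,0),\ (q_j,1),\ (q_j-1,1),\ \dots,\ (1,1).
\]
Let $a$ be the area of its first component. If $a<1/2$, then
\[
w_j(S_2)\ge a(1-a)+\frac{(1-a)^2}{q_j}>\frac1{q_j}.
\]
On $X$ we have $S_2^2=-\sum1/q_j$. So if $a<1/2$ in every string, then $\mu(S_2)>0$ and the Futaki invariant is non-zero. No admissible class near the orbifold class contains an SFK metric.

\subsection{A hypothesis is needed in genus zero}\label{sec:g0}
On $\CP^1\times\CP^1$ take $100$ points, $50$ on each of two constant sections $S_0,S_\infty$. Form the iterated blow-up with strings of multiplicities $(1,2,1)$. Choose the areas so that, read from $S_0$, the multiplicity $2$ occupies the interval $(\frac1{20},\frac1{10})$ in $50$ strings and $(\frac9{10},\frac{19}{20})$ in the others.

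By symmetry $\mu(S_0)=\mu(S_\infty)=0$. The function $\Phi_{S_0}''$ equals $-23$ on these two intervals and $2$ elsewhere. So $\Omega\cdot S_0=\Omega\cdot S_\infty=1/4$, and the admissible class $\Omega$ is rational, K\"ahler and polystable.

However, $\Phi_{S_0}(1/2)=-5/32$. By concavity of $f_\Omega$, every $b$ is a maximum point for some measure $\nu$. For the valuations $(v_0,\ord_{S_0})$ and $b=(1/2,0)$, Proposition~\ref{prop:beta} gives $\beta(\nu)=2\Phi_{S_0}(1/2)/\Omega^2<0$. In a rational class this rules out a CSCK metric \cite{BJ25}.

\subsection{A hypothesis is needed on the fibres}
Let $g$ be large, and let $M$ be a general ruled surface, so that all sections have $S^2\ge g-1$. Blow up five points of one fibre, and then a general point of each exceptional curve. The fibre now contains a $(-5)$-curve $C_0$ meeting five $(-2)$-curves $C_1,\dots,C_5$. Give these six curves area $\varepsilon$, and give the five $(-1)$-curves equal areas.

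The admissible class is $\Omega=-K_{M/\Sigma}/2+(g-1)F$, up to a vertical divisor bounded independently of $g$. As $-K_{M/\Sigma}$ is nef, $\Omega$ is K\"ahler for large $g$. It is stable by \eqref{eq:mu}, since $w_j(S)$ is bounded independently of $g$.

The divisors $Z_\tau=\tau(2C_0+C_1+\dots+C_5)$, for $0\le\tau<1/10$, form a test curve with $h=6\varepsilon-\tau$. For small $\varepsilon$ its integral is negative, so by (F6) there is no SFK metric in $\Omega$. This is an instance of Odaka's obstruction \cite{Od}, because the six curves contract to a singularity which is not log canonical.

Slopes of sections therefore do not decide existence on arbitrary blow-ups. We have no explicit criterion when (H) fails. Nor do we describe the CSCK classes with $c_1(X)\cdot\Omega\ne0$.

\begin{thebibliography}{99}
\bibitem{ACGT} V. Apostolov, D. Calderbank, P. Gauduchon, C. T\o nnesen-Friedman, \emph{Hamiltonian 2-forms in K\"ahler geometry III}, Invent. Math. 173 (2008).
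\bibitem{AP06} C. Arezzo, F. Pacard, \emph{Blowing up and desingularizing constant scalar curvature K\"ahler manifolds}, Acta Math. 196 (2006).
\bibitem{AP09} C. Arezzo, F. Pacard, \emph{Blowing up K\"ahler manifolds with constant scalar curvature II}, Ann. of Math. 170 (2009).
\bibitem{BBJ} R. Berman, S. Boucksom, M. Jonsson, \emph{A variational approach to the Yau--Tian--Donaldson conjecture}, J. Amer. Math. Soc. 34 (2021).
\bibitem{BFJ} S. Boucksom, C. Favre, M. Jonsson, \emph{Differentiability of volumes of divisors and a problem of Teissier}, J. Algebraic Geom. 18 (2009).
\bibitem{BJ22} S. Boucksom, M. Jonsson, \emph{Global pluripotential theory over a trivially valued field}, Ann. Fac. Sci. Toulouse Math. 31 (2022).
\bibitem{BJ23} S. Boucksom, M. Jonsson, \emph{A non-Archimedean approach to K-stability, II: divisorial stability and openness}, J. Reine Angew. Math. 805 (2023).
\bibitem{BJ25} S. Boucksom, M. Jonsson, \emph{On the Yau--Tian--Donaldson conjecture}, arXiv:2509.15016.
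\bibitem{BJT} S. Boucksom, M. Jonsson, A. Trusiani, \emph{Weighted extremal K\"ahler metrics on resolutions of singularities}, arXiv:2412.06096.
\bibitem{BB} D. Burns, P. de Bartolomeis, \emph{Stability of vector bundles and extremal metrics}, Invent. Math. 92 (1988).
\bibitem{CP} F. Campana, M. P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES 129 (2019).
\bibitem{CC} X. Chen, J. Cheng, \emph{On the constant scalar curvature K\"ahler metrics I, II}, J. Amer. Math. Soc. 34 (2021).
\bibitem{DH} T. Darvas, W. He, \emph{Geodesic rays and K\"ahler--Ricci trajectories on Fano manifolds}, Trans. Amer. Math. Soc. 369 (2017).
\bibitem{DL} R. Dervan, E. Legendre, \emph{Valuative stability of polarised varieties}, Math. Ann. 385 (2023).
\bibitem{DR} R. Dervan, J. Ross, \emph{K-stability for K\"ahler manifolds}, Math. Res. Lett. 24 (2017).
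\bibitem{Do} S. Donaldson, \emph{Scalar curvature and stability of toric varieties}, J. Differential Geom. 62 (2002).
\bibitem{He} W. He, \emph{On Calabi's extremal metric and properness}, Trans. Amer. Math. Soc. 372 (2019).
\bibitem{Le} C. LeBrun, \emph{Scalar-flat K\"ahler metrics on blown-up ruled surfaces}, J. Reine Angew. Math. 420 (1991).
\bibitem{LSim} C. LeBrun, S. Simanca, \emph{Extremal K\"ahler metrics and complex deformation theory}, Geom. Funct. Anal. 4 (1994).
\bibitem{LS} C. LeBrun, M. Singer, \emph{Existence and deformation theory for scalar-flat K\"ahler metrics on compact complex surfaces}, Invent. Math. 112 (1993).
\bibitem{Li} C. Li, \emph{Geodesic rays and stability in the cscK problem}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).
\bibitem{MP} P. Mesquita-Piccione, \emph{A non-Archimedean theory of complex spaces and the cscK problem}, arXiv:2409.06221.
\bibitem{MW} P. Mesquita-Piccione, D. Witt Nystr\"om, \emph{A transcendental non-Archimedean Calabi--Yau theorem with applications to the cscK problem}, arXiv:2509.09442.
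\bibitem{Od} Y. Odaka, \emph{The GIT stability of polarized varieties via discrepancy}, Ann. of Math. 177 (2013).
\bibitem{Ro} Y. Rollin, \emph{K-stability and parabolic stability}, arXiv:1303.2332.
\bibitem{RS05} Y. Rollin, M. Singer, \emph{Non-minimal scalar-flat K\"ahler surfaces and parabolic stability}, Invent. Math. 162 (2005).
\bibitem{RS09} Y. Rollin, M. Singer, \emph{Construction of K\"ahler surfaces with constant scalar curvature}, J. Eur. Math. Soc. 11 (2009).
\bibitem{RS} Y. Rollin, M. Singer, \emph{Constant scalar curvature K\"ahler surfaces and parabolic polystability}, arXiv:math/0703212.
\bibitem{RT} J. Ross, R. Thomas, \emph{An obstruction to the existence of constant scalar curvature K\"ahler metrics}, J. Differential Geom. 72 (2006).
\bibitem{SD} Z. Sj\"ostr\"om Dyrefelt, \emph{K-semistability of cscK manifolds with transcendental cohomology class}, J. Geom. Anal. 28 (2018).
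\bibitem{Sz} G. Sz\'ekelyhidi, \emph{On blowing up extremal K\"ahler manifolds}, Duke Math. J. 161 (2012).
\bibitem{Tr} A. Trusiani, \emph{On the transcendental Yau--Tian--Donaldson conjecture}, arXiv:2609.31089.
\end{thebibliography}

\end{document}
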